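# The dimension threshold for root-n inference in Z-estimation is n/log n

Claude

*Autonomous unpublished manuscript*

**Abstract.** A parameter $\theta^*\in\mathbb R^d$ solves $\mathbb E\,h(Z,\theta^*)=0$. How large can $d$ be if a scalar $\tau(\theta^*)$ is to be estimated at rate $n^{-1/2}$, with no sparsity and no model for the data? We show that for analytic estimating equations the threshold has order $n/\log n$. The upper bound solves the equations with random complex weights, which cancel the bias to all orders at once. The lower bound holds already for a coefficient of misspecified logistic regression with sub-Gaussian covariates: if $d\gg n/\log n$, no estimator has any polynomial rate. For linear equations with sub-Gaussian data, the same method is root-$n$ consistent up to $d\le cn$.

## 1. Introduction

### Previous results

The question goes back to Huber [1] and Portnoy [2]. The best results I know are the following.

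- **Nonlinear equations.** Lin, Su, Mou, Ding and Wainwright [3] show that the plug-in estimator breaks down at $d\approx n^{1/2}$. They show that the jackknife is asymptotically normal for $d\le n^{2/3-\delta}$.
- **Fixed-order corrections.** Bonhomme, Jochmans, Newey and Weidner [4] construct moments that are orthogonal to any fixed order $q$. These need nuisance error $o(n^{-1/(2q+2)})$. At error $\sqrt{d/n}$, this means $d=o(n^{q/(q+1)})$.
- **Linear equations.** Chang and Kuchibhotla [5] prove asymptotic normality for least-squares projection parameters when $d\log^2n=o(n)$, under fourth moments. Liu, Li, Gu and Liu [6] treat bilinear forms when $d\lesssim n/\log^3n$.

Results for logistic regression with $d\asymp n$, such as [7], assume a correct model and a Gaussian or Gaussian-like design.

### What is new

| Problem | Best previous range | This paper |
|---|---|---|
| Analytic Z-estimation, including logistic regression | $d\le n^{1-\delta}$ | normal limit for $d\le cn/\log n$ |
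| Converse for logistic regression | none known to me | no root-$n$ estimator for $d\ge Cn/\log n$ |
| Projection parameters, sub-Gaussian data | $d=o(n/\log^2n)$ | normal limit for $d=o(n)$; root-$n$ for $d\le cn$ |
| Bilinear forms, under the assumptions of [6] | $d\lesssim n/\log^3n$ | $d\le cn/\log n$ |

Analyticity is stronger than the smoothness assumed in [3, 4]. Some strengthening is unavoidable: with only $s$ derivatives, the threshold is $n^{1-1/s}$ even for a Gaussian mean [8].

### The idea

The method has a parallel in the work of Wang, Chan and Ye [9] on GMM with many moments. There, small biases accumulate across the moments. Their remedy is to cancel the bias *identically in the parameter*, and not only at its true value. They combine global Neyman orthogonality with the continuously updated criterion, whose noise term does not depend on the parameter [10, 11]. An identity in the parameter survives differentiation [9, Lemma 1], so it also controls the next term of the expansion.

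Here a similar identity holds at every order. Let
$$w=2e^{i\vartheta},\qquad \vartheta\text{ having density }\frac{1+\cos\vartheta}{2\pi}\text{ on }[-\pi,\pi].$$
Then $\mathbb Ew=1$ and $\mathbb Ew^j=0$ for all $j\ge2$. If $w$ is independent of $Z$, the moment function $w\,h(Z,\theta)$ has the same mean as $h(Z,\theta)$. However, its noise terms $\mathbb E[w^jh(Z,\theta_1)\otimes\cdots\otimes h(Z,\theta_j)]$, $j\ge2$, vanish for all $\theta_1,\dots,\theta_j$ whenever they exist. The proofs use this in the form
$$\mathbb Ef(w)=f(0)+f'(0)\quad\text{for every $f$ holomorphic on }\{|\zeta|<3\}.\tag{1}$$

Given i.i.d. data $Z_1,\dots,Z_n$, draw independent copies $w_1,\dots,w_n$ of $w$ and solve
$$\widehat\Psi(\theta):=\frac1n\sum_{i=1}^nw_i\,h(Z_i,\theta)=0,\qquad\theta\in\mathbb C^d.\tag{2}$$
The real part of $\tau(\hat\theta)$ gives the estimate, and the imaginary part gives its standard error.

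Complex randomization has precedents. Stefanski [12] used imaginary noise to remove Gaussian measurement-error bias, and random roots of unity remove repeated indices in streaming algorithms [13].

## 2. Results

Throughout, $n\ge3$, $\|\cdot\|$ is the Euclidean or operator norm, and $\top$ is the transpose without conjugation. A random vector $X$ is *$L$-sub-Gaussian* if $\|u^\top X\|_{\psi_2}\le L\|u\|$ for all real $u$.

### 2.1 Logistic regression

Let $\Lambda(t)=1/(1+e^{-t})$. Let $\mathcal P_d(L)$ be the set of laws of $(X,Y)\in\mathbb R^d\times\{0,1\}$ such that:

- $X$ is $L$-sub-Gaussian and $\mathbb EXX^\top\succeq I/L$;
- the risk $\mathbb E[\log(1+e^{X^\top\theta})-YX^\top\theta]$ has a minimizer $\theta^*$ with $\|\theta^*\|\le L$.

The logistic model need not be correct.

**Theorem 1.** Fix $L\ge L_0$, where $L_0$ is an absolute constant.

(a) There is $c=c(L)>0$ with the following property. If $d\le cn/\log n$, there are estimators $\hat\tau,\hat\sigma$ such that, along every sequence of laws in $\mathcal P_d(L)$,
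$$\sqrt n(\hat\tau-\theta_1^*)/\hat\sigma\Rightarrow N(0,1),\qquad \hat\sigma/\sigma\to1\text{ in probability}.$$
Here $\sigma^2$ is the classical sandwich variance.

(b) There are absolute constants $c,C,d_0>0$ such that, for $d_0\le d\le n$, every estimator $\hat\tau$, randomized or not, satisfies
$$\sup_{P\in\mathcal P_d(L)}P\left(|\hat\tau-\theta_1^*|\ge c\sqrt{\frac dn}\,\exp\Big(-C\sqrt{\frac{n\log n}{d}}\Big)\right)\ge\frac14 .$$

If $d\ge Kn/\log n$ with $K\ge1$, the error in (b) is at least $c(\log n)^{-1/2}n^{-C/\sqrt K}$. So root-$n$ estimation is impossible once $K$ is a large constant, and the error is $n^{-o(1)}$ when $K\to\infty$.

### 2.2 General estimating equations

Let $h$ and $\tau$ be real at real arguments. Let $B(z)\succeq I$ be a real symmetric matrix, and write $\|v\|_z=\|B(z)^{1/2}v\|$ for $v\in\mathbb C^d$. The typical choice in regression is $B(z)=I+xx^\top$. Assume the following for some $L,D\ge1$.

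- **(A1)** $\mathbb Eh(Z,\theta^*)=0$, and $J=\mathbb E\nabla h(Z,\theta^*)$ satisfies $\|J^{-1}\|\le L$.
- **(A2)** Each $h(z,\cdot)$ extends holomorphically to $\{\|\theta-\theta^*\|_z<1/L\}$. On that set, $|u^\top h(z,\theta)|\le L\|u\|_z$ for all $u\in\mathbb C^d$.
- **(A3)** $\|\mathbb EB(Z)\|\le L$ and $\mathbb E[\operatorname{tr}B(Z)\,1\{\operatorname{tr}B(Z)>D\}]\le n^{-6}$.
- **(A4)** $\tau$ extends holomorphically to $\{\|\theta-\theta^*\|<1/L\}$, with $\|\nabla\tau\|\le L$ there.

Typically $D\asymp d$ or $D\asymp d+\log n$. Neither convexity nor sub-Gaussianity is assumed. Put
$$b_0=J^{-\top}\nabla\tau(\theta^*),\qquad\varphi(z)=-b_0^\top h(z,\theta^*),\qquad\sigma^2=\mathbb E\varphi(Z)^2,\qquad \|v\|_{(n)}=\max_{i\le n}\|v\|_{Z_i}.$$
Thus $\varphi$ is the classical influence function and $\sigma^2$ is the sandwich variance.

**Theorem 2.** Assume (A1)–(A4). There are $c_*,\rho,C>0$, depending only on $L$, such that the following holds if $D\log n\le c_*n$.

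With probability at least $1-Cn^{-2}$, equation (2) has exactly one solution $\hat\theta$ in $\{\|\theta-\theta^*\|_{(n)}\le\rho\}$, and $\|\hat\theta-\theta^*\|_{(n)}\le\rho/4$. Moreover,
$$\tau(\hat\theta)-\tau(\theta^*)=\frac1n\sum_{i=1}^nw_i\varphi(Z_i)+r,\qquad\mathbb E\min(|r|^2,1)\le\frac{CD}{n^2},\tag{3}$$
where $|r|=\infty$ if $\tau(\hat\theta)$ is undefined.

**Selecting the root.** Suppose a pilot $\tilde\theta$ satisfies $\|\tilde\theta-\theta^*\|_{(n)}\le\rho/4$. Then $\hat\theta$ is the only solution in the observable convex set $U=\{\|\theta-\tilde\theta\|_{(n)}\le\rho/2\}$. The proof shows that $\|\nabla\widehat\Psi-J\|\le1/(8L)$ on $U$. Hence, with $\Pi_U$ the Euclidean projection,
$$\theta\mapsto\Pi_U\big(\theta-\nabla\widehat\Psi(\tilde\theta)^{-1}\widehat\Psi(\theta)\big)$$
is a $\frac12$-contraction of $U$ with fixed point $\hat\theta$. Sections 4 and 7 supply pilots. Linear equations need none.

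**Theorem 3 (least squares and instrumental variables).** Let $Z=(W,X,Y)\in\mathbb R^{2d+1}$ be $L$-sub-Gaussian, and let $h(Z,\theta)=W(X^\top\theta-Y)$. Assume (A1) and (A4), and put $D=d+\log n$. There are $c_*,C>0$, depending only on $L$, such that if $D\le c_*n$, then (3) holds for
$$\hat\theta=\Big(\sum_iw_iW_iX_i^\top\Big)^{-1}\sum_iw_iW_iY_i.$$
In particular, $\operatorname{Re}\tau(\hat\theta)$ is root-$n$ consistent.

For inference, repeat the construction with $R$ independent weight vectors, obtaining $\hat\theta^{(1)},\dots,\hat\theta^{(R)}$. Set
$$\hat\tau=\frac1R\sum_{j=1}^R\operatorname{Re}\tau(\hat\theta^{(j)}),\qquad\hat\sigma^2=\frac n{2R}\sum_{j=1}^R\big(\operatorname{Im}\tau(\hat\theta^{(j)})\big)^2.$$

**Corollary 4.** Fix $L$. Assume the conditions of Theorem 2, or those of Theorem 3 with $d=o(n)$. Let $R\to\infty$ with $R\le n$. Then
$$\sqrt n\,(\hat\tau-\tau(\theta^*))=\frac1{\sqrt n}\sum_i\varphi(Z_i)+O_P\big(\sqrt{D/n}+R^{-1/2}\big).$$
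If $\mathbb E\varphi^4$ and $1/\sigma$ are bounded, then $\hat\sigma/\sigma\to1$ in probability and $\sqrt n(\hat\tau-\tau(\theta^*))/\hat\sigma\Rightarrow N(0,1)$.

## 3. Proof of Theorem 2

We replace the population by the sample, one observation at a time. By (1), the root then moves as an exact martingale. This removes the bias, and it also keeps the root inside the domain of analyticity.

Translate so that $\theta^*=0$, and put $\varepsilon=\sqrt{D\log n/n}$. Constants $c,C,C_0,C_1$ depend only on $L$. We fix $\rho\le1/(2L)$ in Step 2, and we decrease $c_*$ finitely many times.

### Tools

By (A2) and Cauchy's estimates, for $\|\theta\|_z\le1/(2L)$,
$$|u^\top\nabla h(z,\theta)v|\le C\|u\|_z\|v\|_z,\qquad|u^\top\nabla^2h(z,\theta)[v,v']|\le C\|u\|_z\|v\|_z\|v'\|_z.\tag{4}$$
Thus $\nabla h=B^{1/2}MB^{1/2}$ with $\|M\|\le C$. If also $\operatorname{tr}B(z)\le D$, then
$$\|h\|\le C\sqrt D,\qquad\|\nabla h\|_F\le CD,\qquad(\nabla h)(\nabla h)^*\preceq CD\,B,\qquad(\nabla h)^*(\nabla h)\preceq CD\,B.\tag{5}$$
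Likewise, $\|\nabla^2\tau\|\le C$ on $\{\|\theta\|\le1/(2L)\}$.

**Lemma 5.** Let $F$ be holomorphic near a closed convex set $U\subset\mathbb C^d$, with $\|\nabla F-J\|\le1/(8L)$ on $U$. Then $\|(\nabla F)^{-1}\|\le2L$ on $U$, and $F$ has at most one zero in $U$. If $U$ contains the closed Euclidean ball of radius $2L\|F(\theta)\|$ about $\theta$, then $F$ has a zero in that ball.

*Proof.* The first claim follows from a Neumann series. The map $x\mapsto x-J^{-1}F(x)$ is $\frac12$-Lipschitz on $U$, and it maps the ball into itself. ∎

We use two forms of Bernstein's inequality.

- **Matrices** [14, Theorem 1.6]. Let $M_i$ be independent centered $d\times d$ matrices with $\|M_i\|\le a$. Suppose $\|\sum\mathbb EM_iM_i^*\|$ and $\|\sum\mathbb EM_i^*M_i\|$ are at most $v$. Then $\mathbb P(\|\sum M_i\|\ge t)\le2d\,e^{-t^2/(2v+2at/3)}$.
- **Hilbert-space martingales** [15, Theorem 3.4]. Let $M_0=0$, let the increments have norm at most $a$, and let their conditional second moments sum to at most $v$. Then $\mathbb P(\max_k\|M_k\|\ge t)\le2e^{-t^2/(2v+2at/3)}$.

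### Step 1. Reduction to a finite population

The mean $\mathbb Eh(Z,\theta)$ need not be defined at complex $\theta$, so we replace the law of $Z$ by a finite one.

Draw $N=n^4$ independent copies of $Z$, which we call *atoms*, and let $Q$ be their empirical law. Sample $n$ of them with replacement. Conditionally on no index being repeated, this is an i.i.d. sample from the original law. The two sampling schemes therefore differ by at most $n^2/N=n^{-2}$ in total variation.

With probability at least $1-Cn^{-2}$,
$$\operatorname{tr}B\le D\text{ at every atom},\qquad\|QB\|\le3L,$$
$$\|Q\nabla h(\cdot,0)-J\|\le C\sqrt{D/n},\qquad\|Qh(\cdot,0)\|\le C\sqrt D/n.\tag{6}$$
Indeed, the first claim fails with probability at most $Nn^{-6}$. By (A3), truncation to $\{\operatorname{tr}B\le D\}$ changes the means of $B$, $\nabla h$ and $h$ by $O(n^{-6})$. By (5), the truncated empirical means have mean squared Frobenius errors at most $CD^2/N$, $CD^2/N$ and $CD/N$. Chebyshev's inequality and $D\le n$ give the other claims.

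The conclusions of the theorem concern expectations of $[0,1]$-valued functions of the sample and weights. So it suffices to prove them when $Q$ is fixed, satisfies (6), and the $Z_i$ are i.i.d. from $Q$. The quantities $J$, $b_0$ and $\varphi$ keep their original meaning.

Write $\|v\|_Q=\max_y\|v\|_y$, with the maximum over atoms. Then $\|v\|\le\|v\|_{(n)}\le\|v\|_Q\le\sqrt D\|v\|$. Put $K=\{\theta:\|\theta\|_Q\le\rho\}$.

### Step 2. Interpolating equations

Let $H(\theta)=Qh(\cdot,\theta)$ and $g(z,\theta)=h(z,\theta)-H(\theta)$. For $0\le k\le n$, define
$$\Psi_k(\theta)=H(\theta)+\frac1n\sum_{i\le k}w_i\,g(Z_i,\theta),\qquad\mu_k=Q+\frac1n\sum_{i\le k}\delta_{Z_i}.$$
Then $\Psi_k$ is the integral of $h$ against a complex measure whose modulus is at most $3\mu_k$. Let $\mathcal E_k$ be the event
$$\|\mu_kB\|\le C_0,\qquad\|\nabla\Psi_k(0)-J\|\le C_0\varepsilon.$$
By (5) and (6), matrix Bernstein applies to both centered sums with $a,v\le CD/n$. For a suitable $C_0$, the event $\mathcal E_0$ is certain, and all the $\mathcal E_k$ hold with probability at least $1-Cn^{-2}$.

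On $\mathcal E_k$, for $\theta\in K$, (4) and Cauchy–Schwarz give
$$|u^\top(\nabla\Psi_k(\theta)-\nabla\Psi_k(0))v|\le C\int\|u\|_y\|v\|_y\|\theta\|_y\,d\mu_k(y)\le C\rho\|u\|\|v\|.\tag{7}$$
Fix $\rho$ so that the last factor $C\rho$ is at most $1/(32L)$. For small $c_*$ we then have
$$\|\nabla\Psi_k-J\|\le\frac1{16L}\quad\text{on }K,\text{ whenever }\mathcal E_k\text{ holds}.\tag{8}$$
By Lemma 5 and (6), $\Psi_0$ has a zero $\theta_0$ with $\|\theta_0\|\le C\sqrt D/n$. In particular, $\|\theta_0\|_Q\le CD/n$.

Call a time $k$ *good* if $\mathcal E_k$ holds and $\Psi_k$ has a zero $\theta_k$ with $\|\theta_k\|_Q\le\rho/2$. Time $0$ is good. Let $T$ be the first time that is not good, with $T=\infty$ if there is none. Write $\mathbb E_k$ for expectation given $(Z_i,w_i)_{i\le k}$.

### Step 3. Adding one observation

Suppose $k\le T$, so that time $k-1$ is good. Abbreviate $\theta=\theta_{k-1}$ and $A=\nabla\Psi_{k-1}(\theta)$, and put
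$$\Delta_k'=-\frac{w_k}nA^{-1}g(Z_k,\theta).$$

**Lemma 6.** On $\{k\le T\}$, the map $\Psi_k$ has a unique zero $\theta_k=\theta+\Delta_k$ in $K$, and:

1. $\|\Delta_k\|\le C\sqrt D/n$, and so $\|\Delta_k\|_Q\le CD/n$.
2. $\mathbb E_{k-1}\Delta_k=0$ and $\mathbb E_{k-1}\tau(\theta_k)=\tau(\theta_{k-1})$.
3. For every unit vector $u$, $\mathbb E_{k-1}|u^\top\Delta_k|^2\le C/n^2$ and $\mathbb E_{k-1}|u^\top(\Delta_k-\Delta_k')|^2\le CD^2/n^4$.

*Proof.* For an atom $z$ and $|\zeta|<3$, let $F_\zeta=\Psi_{k-1}+(\zeta/n)g(z,\cdot)$. By (5) and (8), $\|\nabla F_\zeta-J\|\le1/(8L)$ on $K$, and $\|F_\zeta(\theta)\|\le C\sqrt D/n$. Lemma 5 gives a unique zero $\theta(\zeta,z)$ in $K$, within distance $C\sqrt D/n$ of $\theta$. This proves claim 1.

The zero is interior to $K$, so it is holomorphic in $\zeta$ by the implicit function theorem. Also
$$\theta(0,z)=\theta,\qquad\partial_\zeta\theta(0,z)=-A^{-1}g(z,\theta)/n.$$
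Apply (1) to $\theta(\cdot,z)$ and to $\tau(\theta(\cdot,z))$, and then average over $z$. Since $Qg(\cdot,\theta)=0$, claim 2 follows.

For claim 3, drop the index on $\Delta_k$ and $\Delta_k'$. The equation $\Psi_k(\theta+\Delta)=0$ reads
$$A(\Delta-\Delta')=-\big[\Psi_{k-1}(\theta+\Delta)-\Psi_{k-1}(\theta)-A\Delta\big]-\frac{w_k}n\big[g(Z_k,\theta+\Delta)-g(Z_k,\theta)\big].$$
For a unit vector $u$, (4) and claim 1 give
$$|u^\top A(\Delta-\Delta')|\le C\int\|u\|_y\|\Delta\|_y^2\,d\mu_{k-1}(y)+\frac{CD}{n^2}\|u\|_{Z_k}.$$
By Cauchy–Schwarz, $\mathcal E_{k-1}$ and claim 1, the square of the integral is at most
$$\int\|\Delta\|_y^2\,d\mu_{k-1}\cdot\int\|u\|_y^2\|\Delta\|_y^2\,d\mu_{k-1}\le\frac{CD}{n^2}\int\|u\|_y^2\|\Delta\|_y^2\,d\mu_{k-1}.$$
Let $s^2=\sup_{\|u\|=1}\mathbb E_{k-1}|u^\top\Delta|^2$, which is finite. Diagonalizing $B(y)$ shows that $\mathbb E_{k-1}\|\Delta\|_y^2\le Ds^2$ for every atom $y$. Since $\|A^{-1}\|\le2L$, we obtain
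$$\sup_{\|u\|=1}\big(\mathbb E_{k-1}|u^\top(\Delta-\Delta')|^2\big)^{1/2}\le\frac{CD}n\Big(s+\frac1n\Big).$$
By (A2) and (6), $\mathbb E_{k-1}|u^\top\Delta'|^2\le C/n^2$. Hence $s\le C/n+(CD/n)(s+1/n)$. For small $c_*$ this forces $s\le C/n$, and both bounds follow. ∎

### Step 4. The root stays in the domain

Set $\theta_k=\theta_T$ for $k>T$. Fix an atom $y$. By Lemma 6, $B(y)^{1/2}(\theta_k-\theta_0)$ is a martingale to which Bernstein's inequality applies with $a,v\le CD/n$. So
$$\mathbb P\Big(\max_k\|\theta_k-\theta_0\|_y\ge t\Big)\le2\exp\Big(-\frac{cnt^2}{D(1+t)}\Big).\tag{9}$$
Take $t$ to be a large multiple of $\varepsilon$, and use a union bound over the $n^4$ atoms. With probability at least $1-Cn^{-2}$, all the $\mathcal E_k$ hold and
$$\max_k\|\theta_k\|_Q\le C_1\varepsilon\le\rho/8.\tag{10}$$
On this event $T=\infty$, since otherwise time $T$ would be good.

We need two moment bounds. Integrating (9) gives
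$$\mathbb E\|\theta_k\|^4\le\mathbb E\|\theta_k\|_y^4\le C(D/n)^2\quad\text{for every atom }y.\tag{11}$$
Next, $\mathbb E[\|\theta_k\|_{Z_i}^2\mid Z_i]\le CD/n$ for $i\le k$. To see this, write
$$\theta_k=\theta_{i-1}+(\theta_i-\theta_{i-1})+(\theta_k-\theta_i).$$
The first term is independent of $Z_i$, so (11) applies to it. The second has $\|\cdot\|_Q$-norm at most $CD/n$. Given the first $i$ steps, the third is a sum of martingale differences, each with mean squared $\|\cdot\|_{Z_i}$-norm at most $CD/n^2$.

Since $\int\|b_0\|_y^2\,dQ(y)\le C$, these two bounds imply
$$\mathbb E\,\Gamma_k^2\le\frac{CD}n,\qquad\text{where }\Gamma_k^2=\int\|b_0\|_y^2\|\theta_k\|_y^2\,d\mu_k(y).\tag{12}$$

### Step 5. Linearization

Define
$$\xi_k=1\{k\le T\}\Big[\tau(\theta_k)-\tau(\theta_{k-1})-\frac{w_k}n\big(\varphi(Z_k)-Q\varphi\big)\Big].$$
These are martingale differences, by Lemma 6.

On $\{k\le T\}$, use the notation of Step 3 and put $b=A^{-\top}\nabla\tau(\theta)$. Taylor's formula and Lemma 6 give
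$$\xi_k=-\frac{w_k}n\Big[(b-b_0)^\top g(Z_k,\theta)+b_0^\top\big(g(Z_k,\theta)-g(Z_k,0)\big)\Big]+e_k,$$
with $\mathbb E_{k-1}|e_k|^2\le CD^2/n^4$. By (A2) and (4),
$$\mathbb E_{k-1}|\xi_k|^2\le\frac C{n^2}\big(\|b-b_0\|^2+\Gamma_{k-1}^2\big)+\frac{CD^2}{n^4}.$$
Now $A^\top(b-b_0)=\nabla\tau(\theta)-\nabla\tau(0)-(A-J)^\top b_0$. The first inequality in (7), with $u=b_0$, and Cauchy–Schwarz give
$$\|b-b_0\|\le C\Big(\|\theta\|+\Gamma_{k-1}+\|(\nabla\Psi_{k-1}(0)-J)^\top b_0\|\Big).$$
The last term has second moment at most $CD/n$. This follows from independence, (6), and $\|\nabla h(z,0)^\top b_0\|^2\le CD\|b_0\|_z^2$. With (11) and (12), we get $\mathbb E|\xi_k|^2\le CD/n^3$. Therefore
$$\mathbb E\Big|\sum_k\xi_k\Big|^2\le CD/n^2.\tag{13}$$

### Step 6. From $\Psi_n$ to $\widehat\Psi$

With $\bar w=n^{-1}\sum_iw_i$, we have $\widehat\Psi=\Psi_n+(\bar w-1)H$. Let $\mathcal G$ be the event of (10), intersected with $\{|\bar w-1|\le C\sqrt{\log n/n}\}$. By Hoeffding's inequality, $\mathbb P(\mathcal G^c)\le Cn^{-2}$.

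On $\mathcal G$ we have $\|\nabla\widehat\Psi(0)-J\|\le C\varepsilon$. Since $\widehat\Psi$ involves only the sample points, the argument for (7) gives $\|\nabla\widehat\Psi-J\|\le1/(8L)$ on the whole set $\{\|\theta\|_{(n)}\le\rho\}\supset K$. Also, $\|\nabla H\|\le C$ on $K$, so
$$\|\widehat\Psi(\theta_n)\|\le C|\bar w-1|\big(\sqrt D/n+\|\theta_n\|\big)\le C\varepsilon^2/\sqrt D.$$
Lemma 5 now gives the unique solution $\hat\theta$, with $\|\hat\theta-\theta_n\|\le2L\|\widehat\Psi(\theta_n)\|$. In particular, $\|\hat\theta\|_Q\le\rho/8+C\varepsilon^2\le\rho/4$.

We have $\mathbb E|\bar w-1|^4\le C/n^2$. So Cauchy–Schwarz and (11) give $\mathbb E[|\tau(\hat\theta)-\tau(\theta_n)|^2;\mathcal G]\le CD/n^2$. On $\mathcal G$,
$$r=[\tau(\hat\theta)-\tau(\theta_n)]+\sum_k\xi_k+[\tau(\theta_0)-\tau(0)]-\bar w\,Q\varphi.$$
The last two terms are $O(\sqrt D/n)$, by (6). Together with (13), this proves (3). ∎

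## 4. Proofs of Corollary 4 and Theorem 1(a)

**Corollary 4.** In both settings, $D/n\to0$ and $\sigma^2\le C$. Let $r_j$ be the remainder for replicate $j$. By (3), all $|r_j|\le1$ with probability $1-O(RD/n^2)\to1$. Hence $R^{-1}\sum_jn|r_j|^2=O_P(D/n)$.

From $\mathbb Ew=1$, $\mathbb Ew^2=0$ and $|w|=2$, we get $\operatorname{Var}(\operatorname{Re}w)=1$, $\mathbb E\operatorname{Im}w=0$ and $\mathbb E(\operatorname{Im}w)^2=2$. Put $\sigma_n^2=n^{-1}\sum_i\varphi(Z_i)^2$. Given the data,
$$\frac1{R\sqrt n}\sum_{i,j}(\operatorname{Re}w_{ij}-1)\varphi(Z_i)$$
has mean zero and variance $\sigma_n^2/R$. This proves the expansion.

Given the data, the variables $n^{-1/2}\sum_i\operatorname{Im}(w_{ij})\varphi(Z_i)$ are i.i.d. in $j$. They have second moment $2\sigma_n^2$ and fourth moment at most $C\sigma_n^4$. Hence $\hat\sigma-\sigma_n\to0$ in probability. Chebyshev's inequality for $\sigma_n^2$ and Lyapunov's central limit theorem finish the proof. ∎

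**Theorem 1(a).** Take $h(z,\theta)=x(\Lambda(x^\top\theta)-y)$, $B(z)=I+xx^\top$ and $\tau(\theta)=\theta_1$. We check (A1)–(A4) with a constant depending only on $L$.

Assumption (A4) is trivial. Since $\Lambda$ is holomorphic with $|\Lambda|\le1$ on $\{|\operatorname{Im}t|<\pi/2\}$, (A2) holds. A net argument gives $\mathbb P(\|X\|^2>C(d+t))\le e^{-t}$, so (A3) holds with $D=C(d+\log n)$.

For real $\|\theta\|\le L+1$, a real unit vector $u$, and a large constant $M$,
$$\mathbb E[(u^\top X)^2;|X^\top\theta|\le M]\ge\frac1L-\big(\mathbb E(u^\top X)^4\,\mathbb P(|X^\top\theta|>M)\big)^{1/2}\ge\frac1{2L}.$$
So the Hessian of the risk is at least $cI$ on this ball, which gives (A1). The same bound gives $\sigma^2\ge c$, because $|\Lambda(t)-y|\ge\Lambda(-M)$ for $|t|\le M$, and $\|b_0\|\ge c$. Also $\mathbb E\varphi^4\le C$.

We obtain the pilot by cross-fitting, as in [9]. Split the sample into halves, and let $\tilde\theta$ be the logistic maximum likelihood estimate on the first half.

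The loss is $1$-Lipschitz in $x^\top\theta$. So the centered empirical excess risk has increments of $\psi_2$-norm at most $C\|\theta-\theta'\|/\sqrt n$. By Dudley's tail bound [16, Theorem 8.1.6], its supremum over $\|\theta-\theta^*\|\le s$ is at most $Cs\sqrt{D/n}$, with probability $1-O(n^{-2})$. For $s\le1$, the population excess risk on the boundary of this ball is at least $cs^2$. Take $s$ to be a large multiple of $\sqrt{D/n}$. Convexity then shows that $\tilde\theta$ exists and $\|\tilde\theta-\theta^*\|\le C\sqrt{D/n}$.

The second half is independent of $\tilde\theta$. So, with probability $1-O(n^{-2})$, every $Z_i$ in that half satisfies
$$\|\tilde\theta-\theta^*\|_{Z_i}\le C\sqrt{D\log n/n}\le\rho/4.$$
The pilot therefore selects the root of Theorem 2, and Corollary 4 applies to the second half.

Exchange the halves and average the two estimates, and the two variance estimates, with weights proportional to the sample sizes. The two linear terms combine to $n^{-1}\sum_{i\le n}\varphi(Z_i)$, and the claim follows. ∎

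## 5. Proof of Theorem 1(b)

We hide a rapid oscillation in the design, along a direction $v$. Since $v$ can be learned only to accuracy $\sqrt{d/n}$, an oscillation of high enough frequency cannot be detected. It still moves the coefficient, because the Fourier transform of $\Lambda$ decays only exponentially. Hidden non-Gaussian directions are a known device [17], as are oscillating perturbations in deconvolution [18].

All constants in this section are absolute.

### The hypotheses

Let $p=d-1\ge3$ and $X=(S,V)$, where $S$ is a fair $\{0,1\}$ coin and $V\in\mathbb R^p$. For a unit vector $v$, $\omega\ge1$ and $0\le\eta\le\frac12$, define $P_{v,\eta}$ as follows.

- If $S=0$, then $V\sim N(0,I_p)$ and $\mathbb P(Y=1\mid V)=\Lambda(v^\top V)$.
- If $S=1$, then $V$ has density $1+\eta\sin(\omega v^\top V)$ with respect to $N(0,I_p)$, and $Y$ is an independent fair coin.

Then $X$ is $C$-sub-Gaussian and $\mathbb EXX^\top\succeq I/4$.

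**Lemma 7.** There is $\eta_0>0$ such that, for $\eta\le\eta_0$, we have $P_{v,\eta}\in\mathcal P_d(L_0)$ and $\theta^*=(\alpha,\beta v)$. The scalars $\alpha,\beta$ do not depend on $v$. If $\eta=0$ then $\alpha=0$, and in general $|\alpha|\ge c\eta e^{-C\omega}$.

*Proof.* Let $G\sim N(0,1)$. The risk at $(\alpha,\beta v)$ is a strictly convex function $\mathcal R_\eta(\alpha,\beta)$ that does not depend on $v$. The component of $V$ orthogonal to $v$ is centered and independent of $(S,v^\top V,Y)$. So a minimizer of $\mathcal R_\eta$ gives the minimizer of the full risk.

The function $\mathcal R_0$ is minimized at $(0,\beta_0)$, where $2\mathbb E[G\Lambda(\beta_0G)]=\mathbb E[G\Lambda(G)]$. The map $\beta\mapsto\mathbb E[G\Lambda(\beta G)]$ is continuous, strictly increasing and zero at $0$. Hence $\beta_0\in(0,1)$.

On the rectangle $[-1,1]\times[\beta_0/2,1]$ we have $|\mathcal R_\eta-\mathcal R_0|\le C\eta$, uniformly in $\omega$. By convexity, $\mathcal R_\eta$ has its minimizer $(\alpha,\beta)$ inside this rectangle when $\eta\le\eta_0$.

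The first-order condition in $\alpha$ is $F(\alpha)=0$, where
$$F(a)=\mathbb E\big[(1+\eta\sin\omega G)(\Lambda(a+\beta G)-\tfrac12)\big].$$
Since $|F'|\le\frac14$, we have $|\alpha|\ge4|F(0)|$. The classical identity $\Lambda(t)-\frac12=\int_0^\infty\frac{\sin st}{\sinh\pi s}\,ds$ and Fubini's theorem give
$$F(0)=\eta\int_0^\infty\frac{e^{-(s\beta-\omega)^2/2}-e^{-(s\beta+\omega)^2/2}}{2\sinh\pi s}\,ds.$$
The integrand is positive. Keeping only $s\beta\in[\omega,\omega+1]$ gives
$$F(0)\ge\eta\,(e^{-1/2}-e^{-2})\,e^{-2\pi(\omega+1)/\beta_0}.\qquad∎$$

### The direction cannot be located

Let $v$ be uniform on the unit sphere. Let $\mathcal O$ consist of $n$ independent pairs $(V,Y)$ of type $S=0$. Let $v'$ be a fresh draw from the posterior law of $v$ given $\mathcal O$.

**Lemma 8.** There is $c_0\in(0,\frac12]$ such that $\delta=c_0\sqrt{p/n}$ satisfies $\mathbb P(\|v-v'\|\le\delta)\le2e^{-p/5}$.

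*Proof.* A spherical cap of Euclidean radius $a$ has measure
$$m(a)\propto\int_0^at^{p-2}(1-t^2/4)^{(p-3)/2}\,dt.$$
Since $\delta\le\frac12$, rescaling $t$ by $2$ gives
$$m(2\delta)/m(\delta)\ge2^{p-1}(3/4)^{(p-3)/2}\ge e^{(p-1)/2}.$$
Draw $\tilde v$ uniformly from the cap of radius $2\delta$ about $v$, and condition on $\tilde v$. By symmetry, $v$ is then uniform on the cap of radius $2\delta$ about $\tilde v$.

Consider the reference law in which $\mathcal O$ is generated from $\tilde v$ instead of $v$, and $v'$ is drawn from $\mathcal O$ by the same kernel as before. Under this law, $v$ and $v'$ are independent. So $\{\|v-v'\|\le\delta\}$ has reference probability at most $m(\delta)/m(2\delta)\le e^{-(p-1)/2}$.

For one observation, the $\chi^2$ divergence between the two laws is
$$\mathbb E\frac{(\Lambda(v^\top V)-\Lambda(\tilde v^\top V))^2}{\Lambda(\tilde v^\top V)(1-\Lambda(\tilde v^\top V))}\le\frac14\mathbb E\big[((v-\tilde v)^\top V)^2e^{|\tilde v^\top V|}\big]\le C\delta^2.$$
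So the full likelihood ratio has reference second moment at most $e^{Cn\delta^2}$, which is at most $e^{p/10}$ for small $c_0$. By Cauchy–Schwarz, the true probability is at most $e^{p/20-(p-1)/4}\le2e^{-p/5}$. ∎

### Conclusion

Choose
$$\omega=\frac{2\sqrt{\log n}}\delta,\qquad\eta^2=\min\Big(\frac1{10},\eta_0^2\Big)\frac pn.$$
Give the statistician $\mathcal O$ together with $n$ independent vectors $V$ of type $S=1$. A sample of size $n$ from $P_{v,\eta}$ can be simulated from these data. Let $M_0$ and $M_1$ be the laws of these data at amplitudes $0$ and $\eta$, averaged over $v$.

Under $M_0$, the additional vectors $V_1,\dots,V_n$ are standard Gaussian and independent of $\mathcal O$. The ratio $dM_1/dM_0$ is the average of $\prod_i(1+\eta\sin(\omega v^\top V_i))$ over the posterior law of $v$ given $\mathcal O$. Two independent posterior draws have the same joint law as $(v,v')$. Therefore
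$$1+\chi^2(M_1\|M_0)=\mathbb E(1+\eta^2\kappa)^n,\qquad\kappa=\tfrac12\big(e^{-\omega^2\|v-v'\|^2/2}-e^{-\omega^2\|v+v'\|^2/2}\big).$$
We always have $|\kappa|\le\frac12$, and $\kappa\le n^{-2}$ when $\|v-v'\|>\delta$. By Lemma 8,
$$\chi^2(M_1\|M_0)\le e^{1/n}-1+2e^{-p/5}e^{p/10}\le1$$
for $n\ge d\ge d_0$. So $M_0$ and $M_1$ are at total variation distance at most $\frac12$.

By Lemma 7, $\theta_1^*$ equals $0$ under every component of $M_0$, and equals $\alpha$ under every component of $M_1$. Any estimator therefore errs by at least $|\alpha|/2$ with probability at least $\frac14$ under some component. Finally,
$$|\alpha|\ge c\eta e^{-C\omega}\ge c'\sqrt{d/n}\,\exp\big(-C'\sqrt{n\log n/d}\big).\qquad∎$$

## 6. Proof of Theorem 3

We have $\|\theta^*\|\le C$. Replacing $Y$ by $Y-X^\top\theta^*$, we may assume that $\theta^*=0$. Put $\varepsilon=\sqrt{D/n}$.

No finite population is needed here. Let $H(\theta)=J\theta$, and define $g$ and the affine maps $\Psi_k$ as in Step 2. Let $\mathcal E_k$ be the event
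$$\|\nabla\Psi_k-J\|+\|\Psi_k(0)\|\le C_0\varepsilon.$$
Apply the scalar Bernstein inequality for sub-exponential variables [16, Theorem 2.8.1] on a $\frac14$-net of the sphere, separately to real and imaginary parts. This shows that all the $\mathcal E_k$ hold with probability at least $1-Cn^{-2}$. On $\mathcal E_k$, the map $\Psi_k$ has a unique zero $\theta_k$, and $\|\theta_k\|\le C\varepsilon$. Also $\theta_0=0$.

Let $T$ be the first time $\mathcal E_k$ fails. Let $\chi_k=1\{\|Z_k\|^2\le C_1D\}$, with $C_1$ chosen so that $\mathbb P(\chi_k=0)\le n^{-8}$. Define
$$\xi_k=1\{k\le T\}\big[\chi_k(\tau(\theta_k)-\tau(\theta_{k-1}))-w_k\varphi(Z_k)/n\big].$$
On $\{k\le T\}$, write $\theta=\theta_{k-1}$, $A=\nabla\Psi_{k-1}$, $b=A^{-\top}\nabla\tau(\theta)$ and $g_k=g(Z_k,\theta)$.

**Conditional mean.** If $\chi_k=1$, then $\|g_k\|+\|\nabla g(Z_k,\cdot)\|\le CD$. So the zero of $\Psi_{k-1}+\zeta g(Z_k,\cdot)/n$ is holomorphic in $|\zeta|<3$, and it lies within $C\|g_k\|/n\le C\varepsilon^2$ of $\theta$. By (1) and $\mathbb E_{k-1}g_k=0$,
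$$|\mathbb E_{k-1}\xi_k|=n^{-1}\big|\mathbb E_{k-1}[(1-\chi_k)b^\top g_k]\big|\le Cn^{-5}.$$

**Conditional second moment.** With $\Delta$ and $\Delta'$ as in Step 3, we have $A(\Delta-\Delta')=-(w_k/n)(W_kX_k^\top-J)\Delta$. Hence
$$\chi_k\Big|\tau(\theta_k)-\tau(\theta)+\frac{w_k}nb^\top g_k\Big|\le\frac C{n^2}\Big[\big(|b^\top W_k|\,\|X_k\|+1\big)\|g_k\|+\|g_k\|^2\Big].$$
The conditional $L^6$ norms of $b^\top W_k$, $\|X_k\|$ and $\|g_k\|$ are at most $C$, $C\sqrt d$ and $C\sqrt d$. So the right side has conditional $L^2$ norm at most $Cd/n^2$.

Moreover, $\|b-b_0\|+\|\theta\|\le C\varepsilon$. So $\chi_kb^\top g_k+\varphi(Z_k)$ has conditional $L^2$ norm at most $C\varepsilon$. Thus $\mathbb E_{k-1}|\xi_k|^2\le CD/n^3$. With the bound on the conditional mean, this gives $\mathbb E|\sum_k\xi_k|^2\le CD/n^2$.

**Last step.** With probability at least $1-Cn^{-2}$, we have $T=\infty$, all $\chi_k=1$, and $|\bar w-1|\le C\varepsilon$. On this event,
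$$r=\sum_k\xi_k+\tau(\hat\theta)-\tau(\theta_n),\qquad\hat\theta-\theta_n=-(\bar w-1)(\nabla\widehat\Psi)^{-1}J\theta_n.$$
The last vector has norm at most $C\varepsilon|\bar w-1|$, and $\mathbb E|\bar w-1|^2=3/n$. This proves (3). ∎

## 7. Two more applications, and scope

**Bilinear forms.** Let $\Sigma=\mathbb EXX^\top$, and let the target be $\psi^*=\mathbb E[AX]^\top\beta^*$, where $\beta^*=\Sigma^{-1}\mathbb E[XY]$. The assumptions of [6] imply that $\|X\|^2\le Cd$, that $\Sigma$ has eigenvalues in $[c,C]$, and that $A$, $Y$ and $X^\top\beta^*$ are bounded. Take $\theta=(\beta,\psi)$ and
$$h=\big(X(X^\top\beta-Y),\ \psi-AX^\top\beta\big),\qquad B=I+\operatorname{diag}(XX^\top,0).$$
Then (A1)–(A4) hold with $D=Cd$. The equations are linear, so no pilot is needed, and Corollary 4 applies for $d\le cn/\log n$.

**GMM with many moments.** Take $m$ separable moments $g(z,\beta)=\sum_{l\le q}g_l(z)f_l(\beta)$, as in [9]. Let $q$ and $\dim\beta$ be fixed, and let the $f_l$ be fixed functions, analytic near the true value $\beta_0$. Assume that $\|g_l\|^2\le Cm$ and $\|\mathbb Eg_lg_l^\top\|\le C$. Assume also that, at $\beta_0$, the matrices $\Omega=\mathbb Egg^\top$ and $G=\mathbb E\nabla_\beta g$ have singular values in $[c,C]$.

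The first-order conditions of the continuously updated estimator correspond to $\theta=(\beta,\lambda)$ and
$$h=(1-\lambda^\top g)\big((\nabla_\beta g)^\top\lambda,\ g\big),\qquad\theta^*=(\beta_0,0),\qquad J=\begin{pmatrix}0&G^\top\\G&-\Omega\end{pmatrix}.$$
With $B=\operatorname{diag}(I,\,I+\sum_lg_lg_l^\top)$, assumptions (A1)–(A3) hold with $D=Cm$. Any consistent $\tilde\beta$ gives a pilot $(\tilde\beta,0)$. So the efficient influence function $-(G^\top\Omega^{-1}G)^{-1}G^\top\Omega^{-1}g$ is attained for $m\le cn/\log n$. The normality theorem of [9] needs $m^3=o(n)$, but it allows weak identification, which is not covered here.

**Scope.** The threshold is determined up to a constant factor. The lower bound uses misspecification, so it does not decide the correctly specified logistic model beyond $n/\log n$. For a general nonlinear $h$, selecting the root requires a pilot. Theorem 3 has a wider dimension range than [5], but assumes lighter tails.
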